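\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Eddy diffusivity and anomalous dissipation]{Eddy diffusivity and anomalous dissipation in steady Gaussian flows with Kolmogorov spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study diffusion with molecular diffusivity $\kappa$ in a steady, divergence-free Gaussian drift with Hurst index $H\in(0,1/2)$ in dimension $d\geq3$. This includes the isotropic three-dimensional field with Kolmogorov's spectrum. We prove that the homogenized coefficient is bounded above and below uniformly in $\kappa$. On the torus we prove anomalous dissipation for all initial data: every scalar relaxes exponentially, on a time scale all of whose moments are bounded uniformly in $\kappa$. Both results follow from a Poincar\'e inequality for solutions in which the energy carries the factor $\kappa$.
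\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit $\kappa\to0$ for the operator
\begin{equation}\label{operator}
L=\nabla\cdot(\kappa I+S)\nabla=\kappa\Delta+b\cdot\nabla,\qquad b=\nabla\cdot S,
\end{equation}
where $S$ is a random skew-symmetric stream matrix and $(\nabla\cdot S)_j=\sum_i\partial_iS_{ij}$. It generates the passive tracer $dX_t=b(X_t)\,dt+\sqrt{2\kappa}\,dW_t$. Our standing assumption is the following.
\begin{equation}\label{standing}
\begin{minipage}{0.88\textwidth}
We have $d\geq3$ and $H\in(0,\frac12)$. The entries $S_{ij}$, $i<j$, are independent, centered, stationary Gaussian fields whose spectral densities are bounded above and below by positive multiples of $(1+|\xi|)^{-d-2-2H}$.
\end{minipage}
\end{equation}
The increments of $b$ over a distance $r\leq1$ are then of size $r^H$. For $d=3$ and $H=\frac13$, the density $(1+|\xi|^2)^{-17/6}$ gives von K\'arm\'an's model of isotropic turbulence, whose energy spectrum obeys Kolmogorov's $5/3$ law.

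For fixed $\kappa$ the large-scale behavior of \eqref{operator} is well understood. Fehrman \cite{Feh} proves quenched homogenization, large-scale regularity and a Liouville theorem under a moment condition on $S$. The homogenized coefficient is given by
\begin{equation}\label{abar}
\overline a_\kappa e=\E\left[(\kappa I+S)(e+\nabla\phi_e)\right],\qquad \nabla\cdot(\kappa I+S)(e+\nabla\phi_e)=0,
\end{equation}
where $\nabla\phi_e$ is stationary with mean zero. The model, however, is meant to describe turbulent transport, in which $\kappa$ is extremely small. In this regime the general theory only places $\overline a_\kappa$ between multiples of $\kappa$ and $\kappa^{-1}$, and shear flows attain both extremes. The physical expectation, which goes back to Taylor \cite{Tay}, is that turbulence produces an eddy diffusivity of order one however small $\kappa$ is. Our first result confirms this.

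\begin{thm*}[cf.\ Theorem~\ref{thm_eddy} below]
Assume \eqref{standing}. There exists $C<\infty$ such that, for every $\kappa\in(0,1]$ and $e\in\R^d$,
\[\overline a_\kappa e\cdot e\geq C^{-1}|e|^2\quad\text{and}\quad|\overline a_\kappa e|\leq C|e|.\]
\end{thm*}

Since $\overline a_\kappa e\cdot e=\kappa\E|e+\nabla\phi_e|^2$, this says that a scalar with an imposed mean gradient is dissipated at a rate that does not vanish with $\kappa$. The second result is the corresponding statement for the initial value problem. It is set on $\T^d=\R^d/4\Z^d$, where \eqref{standing} is understood as a condition on the variances of the Fourier coefficients.

\begin{thm*}[cf.\ Theorem~\ref{thm_diss} below]
Assume \eqref{standing} on $\T^d$. There are random variables $\Lambda_\kappa\geq1$, with $\sup_{\kappa>0}\E[\Lambda_\kappa^p]<\infty$ for every $p<\infty$, such that every mean zero solution of $\partial_t\theta=L\theta$ satisfies
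\[\|\theta_t\|_{L^2}\leq e^{\pi/2-t/\Lambda_\kappa}\|\theta_0\|_{L^2}\quad\text{for every }t\geq0.\]
\end{thm*}

The energy identity then gives
\[2\kappa\int_0^t\|\nabla\theta_s\|_{L^2}^2\,ds\geq\left(1-e^{\pi-2t/\Lambda_\kappa}\right)\|\theta_0\|_{L^2}^2.\]
This is the anomalous dissipation postulated by Obukhov \cite{Obu} and Corrsin \cite{Cor}. It holds for all data at once, including data that depend on $b$ and $\kappa$. We are not aware of an earlier proof of either theorem for a steady Gaussian flow with Kolmogorov's spectrum.

Both theorems follow from a local estimate. Let $Q=(-\frac12,\frac12)^d$, and let $(u)_D$ denote the average of $u$ over $D$.

\begin{thm*}[cf.\ Theorem~\ref{thm_main} below]
Assume \eqref{standing}. There are random variables $\Lambda_\kappa$, with every moment bounded uniformly in $\kappa>0$, such that for every $\omega\in\R$ and every complex-valued $u\in H^2(3Q)$,
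\[\int_Q|u-(u)_Q|^2\leq\Lambda_\kappa\int_{3Q}\left(\kappa|\nabla u|^2+|Lu-i\omega u|^2\right).\]
\end{thm*}

The heuristic picture is as follows. Near a point where $b\neq0$, the particle is swept through the small eddies at a speed of order one. An eddy of size $r$ displaces it by $r^{1+H}$, and a new one is met after each time $r$. The scale $r$ should therefore be mixed in time $r^{1-2H}$, which is summable over dyadic scales exactly when $H<\frac12$. In the plane the net transverse displacement caused by an eddy vanishes, which is why we need $d\geq3$.

There are three obstacles to a proof. First, a solution depends on the whole environment, so the eddies are not independent of the function on which they act. Second, there is no separation of scales. Third, the sweeping fails on $\{b=0\}$, a fractal set whose expected dimension is $d(1-H)$, which is two in Kolmogorov's case.

We address the first two obstacles by freezing everything except one family of eddies of a single size. Of the frozen field we use only incompressibility and H\"older continuity. A matrix concentration inequality then compares the quenched flow with its average over these eddies, simultaneously on all functions resolved at that scale. For the third obstacle we show, by counting Cameron--Martin shifts, that the stagnation set cannot form a barrier.

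We do not prove that $\overline a_\kappa$ converges as $\kappa\to0$, or that $\sup_\kappa\Lambda_\kappa$ is almost surely finite. We make no claim for $H\geq\frac12$.

\subsection{The organization of the paper}
Section~\ref{sec_prob} collects the Gaussian facts that we need and proves the matrix inequality. Section~\ref{sec_stream} proves the local estimate in a region where the speed is of order one. Section~\ref{sec_stag} treats the stagnation set and completes the proof of the local estimate. The two applications are in Section~\ref{sec_app}.

\subsection{Overview of the literature}
Homogenization with an unbounded stream matrix was developed by Oelschl\"ager \cite{Oel}, Avellaneda and Majda \cite{AM}, Kozma and T\'oth \cite{KT}, and Fehrman \cite{Feh}. For the dependence on $\kappa$ in steady planar flows, see Fannjiang and Papanicolaou \cite{FP}, Koralov \cite{Kor}, and the review of Isichenko \cite{Isi}. Fannjiang and Komorowski \cite{FK} obtained a finite, nonzero limit as $\kappa\to0$ for Gaussian flows that decorrelate in time. Inequalities like our third theorem are the coarse-grained Poincar\'e inequalities of Armstrong and Kuusi \cite{AK}; see also Lau \cite{Lau}. The closest result for steady random drifts is that of Armstrong, Bou-Rabee and Kuusi \cite{ABK}. They prove estimates that are uniform in the molecular diffusivity for self-similar drifts with Hurst index close to $-1$. Their argument is perturbative in that index and does not reach continuous velocity fields.

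Anomalous dissipation is known for Kraichnan's model, in which the velocity is white in time \cite{BGK,LR,Row}. It is also known for specially constructed flows. These include the time-dependent examples of Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}, Colombo, Crippa and Sorella \cite{CCS}, Armstrong and Vicol \cite{AV}, and Hess-Childs and Rowan \cite{HR}, and the steady example of Johansson and Sorella \cite{JS}. In the other direction, Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM} rule it out for broad classes of random steady planar flows, and for some higher-dimensional flows of special form.

Several ideas are borrowed. That a dominant stream turns a steady field into a white noise goes back to Kesten and Papanicolaou \cite{KP}. The role of sweeping in rough Gaussian flows is discussed in \cite{CGHKV}. That small-scale transport noise acts like a diffusion on large scales is the scaling limit of Galeati \cite{Gal}. Proposition~\ref{prop_matrix} combines Tropp's method \cite{Tro} with the convexity argument behind Finner's inequality \cite{Fin}. Its use together with a bound on effective resistances is modeled on the spectral sparsification of Spielman and Srivastava \cite{SS}.

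\section{The probabilistic tools}\label{sec_prob}

In this section we isolate the properties of $b$ that are used later, and we prove a concentration inequality for matrices. Fix $\gamma\in(\frac H{1+H},H)$, and then $\beta>0$ so small that
\begin{equation}\label{param}
\gamma(1+H)\geq H+2\beta,\qquad\gamma(1-2H-3\beta)\geq2\beta,\qquad 2s:=1-2H-9\beta>0.
\end{equation}
Put $\eta=s\beta$ and $\sigma=\frac d2+1+H$. We write $[b]_\gamma$ for the $\gamma$-H\"older seminorm. For given $u$ and $\omega$ we write
\[\cE(D)=\int_D\left(\kappa|\nabla u|^2+|Lu-i\omega u|^2\right).\]
Constants and exponents denoted by $C$ depend only on $d$, $H$, the choices above, and the constant $K$ below. A bound $C_p\lambda^p$ is asserted for every $p<\infty$. Exceptional events may depend on $\kappa$, but never on $u$ or $\omega$.

\subsection{Gaussian fields}
By a Gaussian field we mean a continuous, divergence-free Gaussian vector field, which need not be centered. Let $\|\cdot\|_{\mathcal H}$ be its Cameron--Martin norm. We use two standard facts \cite{Bog}. The Cameron--Martin formula and the Cauchy--Schwarz inequality give, for every Borel set $\mathcal S$,
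\begin{equation}\label{cm}
\P[b\in\mathcal S]^2\leq e^{\|h\|_{\mathcal H}^2}\,\P[b+h\in\mathcal S].
\end{equation}
Next, suppose that $\|\sum a_jh_j\|_{\mathcal H}\leq|a|$ for all $a\in\R^M$. Then the covariance of $b$ dominates $\sum h_j\otimes h_j$. Hence, in law,
\begin{equation}\label{split}
b=b'+\sum_jg_jh_j,
\end{equation}
where the $g_j$ are independent standard Gaussians that are independent of $b'$.

We say that $b$ has \emph{amplitude} $\alpha$ in a domain $D$ if
\[\|\nabla\cdot\Psi\|_{\mathcal H}\leq\alpha^{-1}\|\Psi\|_{H^\sigma(\R^d)}\quad\text{for every skew-symmetric }\Psi\in C^\infty_c(D;\R^{d\times d}).\]
It then also has every smaller amplitude. The local theory requires only that
\begin{equation}\label{local}
b\text{ has amplitude }K^{-1}\text{ in }3Q\quad\text{and}\quad\E|b(x)-b(y)|^2\leq K^2|x-y|^{2H}\text{ for }x,y\in3Q.
\end{equation}
Under \eqref{standing} the Cameron--Martin norm of $S$ is equivalent to the $H^\sigma$ norm, so \eqref{local} holds both on $\R^d$ and on $\T^d$. Kolmogorov's criterion and the equivalence of Gaussian moments show that \eqref{local} implies
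\begin{equation}\label{holder}
\P\left[[b]_\gamma>\lambda^{-1}\text{ on }3Q\right]\leq C_p\lambda^p.
\end{equation}

We will often rescale. Let $\delta\in(0,1]$ and $\mu>0$. If $b$ has amplitude $\alpha$, then
\begin{equation}\label{rescale}
\tilde b=\mu^{-1}b(x+\delta\,\cdot)\quad\text{has amplitude}\quad\alpha\delta^H/\mu.
\end{equation}
In the new variables, $\frac\delta\mu(L-i\omega)$ has the same form as $L-i\omega$, with drift $\tilde b$, diffusivity $\kappa/(\delta\mu)$ and frequency $\delta\omega/\mu$. The integrand of $\cE$ is multiplied by at most $\max(\delta/\mu,\delta^2/\mu^2)$. The choice $\mu=\delta^H$ preserves \eqref{local}.

\subsection{A matrix inequality}
The next proposition concerns a family of random matrices in which each underlying variable affects only a small, predictable part of the family.

\begin{prop}\label{prop_matrix}
Let $(A,m)$ be a finite measure space and let $g_1,\dots,g_M$ be independent. Let $X_\zeta(g)$, $\zeta\in A$, be jointly measurable $n\times n$ Hermitian matrices with $0\leq X_\zeta\leq I$. Suppose that for each $j$ there is a set $D_j\subseteq A$, determined by $g_1,\dots,g_{j-1}$ and with $m(D_j)\leq\mu$, such that changing $g_j$ does not change $X_\zeta$ when $\zeta\notin D_j$. Then, with probability at least $1-ne^{-t}$,
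\[\int_A\E[X_\zeta]\,dm\leq2\int_AX_\zeta\,dm+2\mu tI.\]
\end{prop}

\begin{proof}
Let $\E_j$ denote expectation conditional on $g_1,\dots,g_j$. Put
\[Y_j(\zeta)=\log\E_j[e^{-X_\zeta}],\qquad Z_j=\mu^{-1}\int_A(Y_j-Y_0)\,dm.\]
Since $Y_j=Y_{j-1}$ outside $D_j$, and $\tr\exp$ is convex,
\[\tr e^{Z_j}\leq\Big(1-\frac{m(D_j)}\mu\Big)\tr e^{Z_{j-1}}+\frac1\mu\int_{D_j}\tr e^{Z_{j-1}-Y_{j-1}(\zeta)+Y_j(\zeta)}\,dm.\]
Lieb's concavity theorem gives $\E\tr e^{G+Y}\leq\tr e^{G+\log\E e^Y}$ for a fixed Hermitian $G$ and a random Hermitian $Y$ \cite[Corollary~3.3]{Tro}. We have $\log\E_{j-1}e^{Y_j}=Y_{j-1}$, so the conditional expectation of the last integrand is at most $\tr e^{Z_{j-1}}$. Therefore $\E\tr e^{Z_M}\leq n$, and $Z_M\leq tI$ with probability at least $1-ne^{-t}$.

Finally, $Y_M=-X_\zeta$. Also $Y_0\leq-\frac12\E X_\zeta$, because $e^{-x}\leq1-\frac x2$ on $[0,1]$ and the logarithm is operator monotone. Hence $\mu Z_M\geq\int_A(\frac12\E X_\zeta-X_\zeta)\,dm$.
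\end{proof}

\section{The estimate in a stream}\label{sec_stream}

In this section we work in a region where $|b|$ is of order one. Proposition~\ref{prop_step} bounds the oscillation of $u$ at one scale by its oscillation at a slightly smaller scale, with almost no loss. Proposition~\ref{prop_stream} iterates this bound down to the scale at which molecular diffusion takes over.

The oscillation is that of $U(t,x)=e^{-i\omega t}u(x)$ in space and time. We define
\[o_\rho(x)^2=\fint_{B_\rho(x)}|u-(u)_{B_\rho(x)}|^2+\min(1,|\omega|\rho)^2\fint_{B_\rho(x)}|u|^2,\qquad J(\rho,D)=\int_Do_\rho^2.\]
Splitting a translation into steps of length at most $\rho/2$ gives, for $\rho\leq\rho'$ and $\rho\leq\frac1{16}$,
\begin{equation}\label{chain}
J(\rho',D)\leq C\Big(\frac{\rho'}{\rho}\Big)^2J(\rho,D+B_{C\rho'}),\qquad\int_{B_{1/2}}|u-(u)_{B_{1/2}}|^2\leq C\rho^{-2}J(\rho,B_{5/8}).
\end{equation}

\begin{prop}\label{prop_step}
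There exist $r_*>0$ and $C<\infty$ with the following property. Let $r\leq r_*$ and
\[R=r^{1-\beta},\qquad T=r^{1-2H-3\beta},\qquad B=B_{20\sqrt d\,T}(x_0).\]
Let $0<\kappa\leq r^{1+2H+6\beta}$, let $v\in\R^d$ satisfy $\frac12\leq|v|\leq2$, and let $b$ be a Gaussian field with amplitude $r^{\beta/4}$ in $2B$. Outside an event of probability at most $\exp(-r^{-\eta/4})$, the following holds. If $|b-v|\leq r^\beta$ and $[b]_\gamma\leq1$ in $2B$, then for every $\omega\in\R$ and $u\in H^2(2B)$,
\begin{equation}\label{step}
J(R,B_{T/2}(x_0))\leq Cr^{-\eta}J(r,B)+CT\cE(B).
\end{equation}
\end{prop}

\begin{proof}
We translate, rotate and divide the operator by $|v|$, so that $x_0=0$ and $v=e_1$. This changes all quantities by bounded factors. By density we may take $u$ smooth. If $|\omega|>1/r$, then $J(R,B_{T/2})\leq C\int_{B_T}|u|^2\leq CJ(r,B)$, so we assume that $|\omega|\leq1/r$. Write $x=(x_1,y)$ with $y\in\R^{d-1}$, and put
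\[\ve=r^\beta,\qquad\vartheta=r^{1+H+\beta/2},\qquad N=\lfloor T/r\rfloor.\]
Then $\ve R=r$, and $N\vartheta^2$ is comparable to $R^2$.

\smallskip
\emph{Step 1. The eddies.} Choose $\varphi\in C_c^\infty(\frac13,\frac23)$ with integral one, and $\chi\in C_c^\infty(\R^{d-1})$ equal to one on $[-5,5]^{d-1}$. For $i\in\{1,\dots,d\}$ choose an index $l\notin\{1,i\}$, which is possible because $d\geq3$. Let
\[h^i=(\partial_l\psi)e_i-(\partial_i\psi)e_l,\qquad\psi(x)=\varphi(x_1)\,x_l\,\chi(y).\]
This field is the divergence of a smooth, compactly supported skew-symmetric matrix, and
\begin{equation}\label{lineint}
\int_\R h^i(x_1,y)\,dx_1=e_i\quad\text{for }y\in[-5,5]^{d-1}.
\end{equation}
For $j=(z,i)$ with $z\in r\Z^d$, let $h_j=\vartheta r^{-1}h^i((\cdot-z)/r)$. We keep those $h_j$ that are supported in $B$.

The supports have bounded overlap. The stream matrix of $\sum a_jh_j$ therefore has $H^\sigma$ norm at most $C\vartheta r^{d/2-\sigma}|a|=Cr^{\beta/2}|a|$. For small $r$ this gives $\|\sum a_jh_j\|_{\mathcal H}\leq|a|$, so we may use \eqref{split}.

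We condition on the event $\max_j|g_j|\leq r^{-\beta/2}$, whose complement has probability at most $r^{-C}\exp(-\frac12r^{-\beta})$. The $g_j$ remain independent and centered, with variance in $[\frac12,1]$. The sum $\sum g_jh_j$ is now bounded by $Cr^H$, and its $\gamma$-H\"older seminorm by $Cr^{H-\gamma}$. It is thus enough to fix a deterministic $b'$ such that, for all admissible values of $g$,
\begin{equation}\label{flat}
|b-e_1|\leq C\ve\quad\text{and}\quad[b]_\gamma\leq C\quad\text{in }2B.
\end{equation}
We may also assume that $b'$ is smooth. Indeed, the set of fields for which \eqref{step} holds for all $u$ and $\omega$ is closed under uniform convergence on $B$. A bound on the probability of failure therefore passes from mollifications of $b'$ to $b'$, by Fatou's lemma.

\smallskip
\emph{Step 2. The section maps.} Fix a continuous path $w\colon[-20T,20T]\to\R^d$ with $|w|\leq\ve r$, and consider the equation
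\begin{equation}\label{ode}
\dot x_t=b(x_t+w_t).
\end{equation}
Let $\Sigma_n$ be the hyperplane $\{x_1=nr\}$ in space-time, with coordinates $\zeta=(t,y)\in\R^d$. In these coordinates $e_1$ denotes the time direction. For $-2N\leq n<n'\leq2N$, following \eqref{ode} from $\Sigma_n$ to $\Sigma_{n'}$ defines a map $\Phi_{n,n'}$, and
\begin{equation}\label{near}
\Phi_{n,n'}\zeta=\zeta+(n'-n)re_1+O(\ve(n'-n)r).
\end{equation}
Let $A_k=[-kT,kT]^d$. The maps $\Phi_{n,n'}$ and their inverses send $A_k$ into $A_{k+5}$ for $k\leq10$. All trajectories used below stay in $B$.

The space-time vector field $(1,b(x+w_t))$ is divergence-free. Define the flux measure on $\Sigma_n$ by
\[dm_n=b_1((nr,y)+w_t)\,dt\,dy=(1+O(\ve))\,d\zeta.\]
Then $\Phi_{n,n'}$ carries $m_n$ to $m_{n'}$. Moreover, flowing from $\zeta\in\Sigma_n$ for a time $t'$ carries $dm_n\,dt'$ to Lebesgue measure on space-time. These facts follow from the divergence theorem when $w$ is smooth, and by approximation in general.

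The eddies vanish within distance $r/3$ of the hyperplanes. Consequently $m_n$ does not depend on $g$, and $\Phi_{k,k+1}$ depends only on the eddies that lie between $\Sigma_k$ and $\Sigma_{k+1}$.

\smallskip
\emph{Step 3. Comparison with the averaged flow.} Let $\mathbb Y=r\Z^{d-1}\cap[-16T,16T]^{d-1}$. We identify a function $f$ on $\mathbb Y$ with its piecewise constant extension. We write $\overline f$ for its mean, and $\mathcal D(f)$ for the sum of $|f(y)-f(y')|^2$ over neighboring points. Let $\mathcal V$ be the space of triples $F=(f,f',a)$, where $f,f'\colon\mathbb Y\to\mathbb C$ and $a\in\mathbb C$, with norm
\[\|F\|^2=r^{d-1}\left(\mathcal D(f)+\mathcal D(f')+|\overline f|^2+|\overline{f'}|^2\right)+r^2T^{d-1}|a|^2.\]
Fix $n<n'$. For $\zeta=(t,y)\in A_{10}$, write $\Phi_{n,n'}\zeta=(t+\tau,y')$ and define
\[\ell_\zeta(F)=f(y)-e^{-i\omega\tau}f'(y')+\frac{1-e^{-i\omega\tau}}{\omega}\,a,\]
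with the obvious meaning when $\omega=0$.

Since $d-1\geq2$, the effective resistance between any two points of the grid $\mathbb Y$ is at most $C\log(1/r)$. Thus $|f(y)-\overline f|^2\leq C\log(1/r)\mathcal D(f)$. Also $|\tau a|^2\leq CT^2|a|^2\leq Cr^{1-d}\|F\|^2$. Hence
\[|\ell_\zeta(F)|^2\leq\Gamma\|F\|^2,\qquad\Gamma=Cr^{1-d}\log(1/r).\]

We apply Proposition~\ref{prop_matrix} to the forms $\Gamma^{-1}|\ell_\zeta|^2$ on $(A_{10},m_n)$, ordering the eddies by their first coordinate. An eddy between $\Sigma_k$ and $\Sigma_{k+1}$ can affect $\ell_\zeta$ only if $n\leq k<n'$ and the $y$-coordinate of $\Phi_{n,k}\zeta$ is within $Cr$ of that of the eddy. The set of such $\zeta$ is determined by earlier eddies. By invariance of the flux, its measure is at most $\mu=CTr^{d-1}$. We have $\mu\Gamma=CT\log(1/r)$, and we take $t=r^{-\eta/2}$ in the proposition. This yields
\begin{equation}\label{compare}
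\int_{A_{10}}\E|\ell_\zeta(F)|^2\,dm_n\leq2\int_{A_{10}}|\ell_\zeta(F)|^2\,dm_n+Tr^{-\eta}\|F\|^2\quad\text{for all }F\in\mathcal V.
\end{equation}
Both integrals, as forms on $\mathcal V$, are Lipschitz in $\omega$ with constant at most $r^{-C}$. We take a union bound over the pairs $(n,n')$ and over a grid of frequencies with spacing a large power of $r$. It shows that \eqref{compare} holds for all $n<n'$ and all $|\omega|\leq1/r$, outside an event of probability at most $r^{-C}\exp(-r^{-\eta/2})$.

\smallskip
\emph{Step 4. The choice of $w$.} Let $W$ be an independent Brownian motion, started from the origin at time $-20T$. Let $w$ be $\sqrt{2\kappa}W$, stopped when its modulus reaches $\ve r$. Since $\kappa T\leq r^{2+3\beta}$, the stopping occurs before time $20T$ with probability at most $\frac1{10}$.

By Fubini's theorem, outside a set of $g$ of probability $r^{-C}\exp(-r^{-\eta/2})$, the conclusion of Step~3 holds with $W$-probability at least $\frac9{10}$. This set and the truncation in Step~1 form the exceptional event. From now on $g$ lies outside it, and $u$ and $\omega$ are arbitrary but fixed.

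For $\zeta=(t_0,y)\in A_{15}\subseteq\Sigma_{-2N}$, let $x_t$ be the solution of \eqref{ode} through $\zeta$. Put $X_t=x_t+w_t$ and
\[Z(\zeta)=\sup_{t_0\leq t\leq t_0+5T}|U(t,X_t)-U(t_0,X_{t_0})|.\]
Until the stopping time, $X$ is the diffusion generated by $L$, and $(\partial_t+L)U=e^{-i\omega t}(Lu-i\omega u)$. It\^o's formula and Doob's inequality give
\[\E_W\left[Z(\zeta)^2\mathbf 1_{\{\text{no stopping}\}}\right]\leq C\,\E_W\int_{t_0}^{t_0+5T}\left(\kappa|\nabla u|^2+|Lu-i\omega u|^2\right)(X_t)\,dt.\]
We integrate in $\zeta$ and change variables as in Step~2, separately for each $w$. The resulting bound is $CT\cE(B)$. By Markov's inequality, there is therefore a path $w$ for which the conclusion of Step~3 holds and
\begin{equation}\label{mart}
\int_{A_{15}}Z^2\,dm_{-2N}\leq CT\cE(B).
\end{equation}
We fix such a path.

For a large constant $C_0$, define
\[f_n(y)=(u)_{B_r((nr,y))},\qquad v_n(t,y)=e^{-i\omega t}f_n(y),\qquad j_n=r^{d-1}\sum_{y\in\mathbb Y}o_{C_0r}((nr,y))^2.\]
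The oscillation of $v_n$ on a ball of radius $Cr$ is bounded by a multiple of $o_{C_0r}$ at the nearest lattice point. Abbreviate $J=J(r,B)$ and
\[M=r^{-\eta}J+T\cE(B).\]
By \eqref{chain},
\begin{equation}\label{sumj}
\sum_{|n|\leq2N}Tj_n\leq CNJ.
\end{equation}

Compare $v_n(\zeta)$ with the average of $U(t,X_t)$ over the time $r$ that follows the crossing of $\Sigma_n$ at $\zeta$. During that time $X_t$ is within $Cr$ of $(nr,y)$. By the change of variables of Step~2, the squared difference has integral at most $CTj_n$ over $A_{15}$. Together with \eqref{mart}, this proves
\begin{equation}\label{quenched}
\cQ_{n,n'}:=\int_{A_{10}}|v_n-v_{n'}\circ\Phi_{n,n'}|^2\,dm_n\leq CT(j_n+j_{n'}+\cE(B)).
\end{equation}

Let $c=\overline{f_n}$ and $F=(f_n-c,f_{n'}-c,\omega c)$. Then $|\ell_\zeta(F)|=|v_n-v_{n'}\circ\Phi_{n,n'}|(\zeta)$. Since $|\overline{f_{k+1}}-\overline{f_k}|^2\leq CT^{1-d}j_k$, the Cauchy--Schwarz inequality and \eqref{sumj} give
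\[Tr^{d-1}|\overline{f_{n'}}-\overline{f_n}|^2\leq C(r/T)^{d-3}J\leq CJ.\]
The other terms of $\|F\|^2$ are at most $C(j_n+j_{n'})$. Let primes on $\Phi$, $\E$ and $\Var$ refer to an independent copy of $g$, with $b'$, $w$ and the functions $v_n$ held fixed. Then \eqref{compare} and \eqref{quenched} give
\begin{equation}\label{annealed}
\int_{A_{10}}\E'|v_n-v_{n'}\circ\Phi'_{n,n'}|^2\,dm_n\leq CM+Cr^{-\eta}T(j_n+j_{n'}).
\end{equation}

By \eqref{sumj} we can choose $n_-\in[-2N,-N)$ and $n_+\in(N,2N]$ with $Tj_{n_\pm}\leq CJ$. Define
\[\overline v_k=\E'[v_{n_+}\circ\Phi'_{k,n_+}],\qquad V_k=\Var'[\overline v_k\circ\Phi'_{k-1,k}].\]
The maps $\Phi'_{k-1,k}$ are independent, so $k\mapsto\overline v_k(\Phi'_{n,k}\zeta)$ is a martingale. Thus
\[\E'|v_n-v_{n_+}\circ\Phi'_{n,n_+}|^2=|v_n-\overline v_n|^2+\sum_{n<k\leq n_+}\E'[V_k\circ\Phi'_{n,k-1}].\]
We insert this identity into \eqref{annealed} in two ways. First we take $n=n_-$, and use invariance of the flux and the inclusion $A_5\subseteq\Phi'_{n_-,k-1}A_{10}$. Then we sum over $|n|\leq N$, and use \eqref{sumj}. We obtain
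\begin{equation}\label{budget}
\sum_{|k|\leq N}\int_{A_5}V_k\leq CM,\qquad\sum_{|k|\leq N}\int_{A_{10}}|v_k-\overline v_k|^2\leq CNM.
\end{equation}

\smallskip
\emph{Step 5. The effect of one eddy.} Let $\phi_r$ be a standard mollifier on $\R^d$ that is supported in $B_r$. We claim that, for $|k|\leq N$, $\zeta_0\in A_4$ and $c\in\mathbb C$,
\begin{equation}\label{kick}
|\nabla(\overline v_k*\phi_r)(\zeta_0)|\leq\frac C\vartheta\fint_{B_{3r}(\zeta_0)}V_k^{1/2}+\frac{C\ve}r\fint_{B_{3r}(\zeta_0)}|\overline v_k-c|.
\end{equation}
Fix $i$. Among the eddies of type $i$ between $\Sigma_{k-1}$ and $\Sigma_k$, let $h$ be one whose lattice point is transversally nearest to $\zeta_0$, and let $g'$ be its coefficient. Write $\Phi=\Phi'_{k-1,k}$, and let $\Phi_0$ be the same map with $g'$ set to zero.

For $|\zeta-\zeta_0|\leq2r$, run the two trajectories backward from $\zeta\in\Sigma_k$ until the second reaches $\Sigma_{k-1}$. Let $\delta$ be their largest distance at equal times. By \eqref{flat}, $\delta\leq Cr^{1+H}+Cr\delta^\gamma$, and so $\delta\leq Cr^{1+H}$ by \eqref{param}. The part of the field that is common to both equations therefore contributes at most
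\[Cr\delta^\gamma\leq Cr^{1+H+2\beta}\leq C\ve\vartheta\]
to their final difference.

The curve $x_t+w_t$ stays within $C\ve r$ of a line parallel to the $x_1$-axis and traversed at unit speed. Since $|\nabla h|\leq C\vartheta r^{-2}$, \eqref{lineint} shows that the time integral of $h$ along this curve is $\vartheta e_i+O(\ve\vartheta)$. Finally, the velocity is $e_1+O(\ve)$, so moving the first trajectory onto $\Sigma_{k-1}$ turns its displacement in $x_1$ into an opposite displacement in time. Hence
\[\Phi^{-1}\zeta-\Phi_0^{-1}\zeta=\pm g'\vartheta e_i+O(\ve\vartheta(1+|g'|)),\]
with a sign that depends only on $i$.

Let $\phi=\phi_r(\zeta_0-re_1-\cdot)$. By \eqref{near} and Taylor's formula,
\[\phi(\Phi^{-1}\zeta)-\phi(\Phi_0^{-1}\zeta)=\mp g'\vartheta\,(\partial_i\phi_r)(\zeta_0-\zeta)+O\big(\ve\vartheta(1+|g'|)r^{-d-1}\big)\mathbf 1_{\{|\zeta-\zeta_0|\leq2r\}}.\]
Invariance of the flux and the independence of $g'$ and $\Phi_0$ give
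\[\E'\Big[g'\int(\overline v_k\circ\Phi-c)\,\phi\,dm_{k-1}\Big]=\E'\Big[g'\int(\overline v_k-c)(\phi\circ\Phi^{-1}-\phi\circ\Phi_0^{-1})\,dm_k\Big].\]
Because $g'$ is centered, the left side is bounded by $C\fint_{B_{3r}(\zeta_0)}V_k^{1/2}$. The right side equals $\mp\vartheta\,\E'[g'^2]\,\partial_i(\overline v_k*\phi_r)(\zeta_0)$, up to an error of at most $C\ve\vartheta r^{-1}\fint_{B_{3r}(\zeta_0)}|\overline v_k-c|$. This proves \eqref{kick}.

\smallskip
\emph{Step 6. Conclusion.} Take $c=v_k(\zeta_0)$ in \eqref{kick}, square, integrate and sum. By \eqref{sumj} and \eqref{budget},
\[R^2\sum_{|k|\leq N}\int_{A_4}|\nabla(\overline v_k*\phi_r)|^2\leq C\frac{R^2}{\vartheta^2}M+C\Big(\frac{\ve R}r\Big)^2NM\leq CNM.\]
The same two estimates give $\sum_{|k|\leq N}\int_{A_4}|v_k-\overline v_k*\phi_r|^2\leq CNM$. Therefore
\begin{equation}\label{across}
\sum_{|k|\leq N}\int_{A_3}|v_k(\cdot+\zeta')-v_k|^2\leq CNM\quad\text{for }|\zeta'|\leq5R.
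\end{equation}
For $0<l\leq3R/r$, \eqref{near} shows that $\Phi_{k,k+l}\zeta$ is within $Cr$ of $\zeta+lre_1$. So \eqref{sumj} and \eqref{quenched} give
\begin{equation}\label{along}
\sum_{|k|\leq N}\int_{A_3}|v_{k+l}(\cdot+lre_1)-v_k|^2\leq C\sum_{|k|\leq N}(\cQ_{k,k+l}+Tj_{k+l})\leq CNM.
\end{equation}

Let $f$ be the function on $\R^d$ that equals $f_n(y)$ on the lattice cube centered at $(nr,y)$. The integrands in \eqref{across} and \eqref{along} do not depend on $t$, and $T/N$ is comparable to $r$. Combining the two estimates, we find
\[\int_{B_{3T/4}}|e^{-i\omega t}f(\cdot+z)-f|^2\leq CM\quad\text{for }|t|\leq R,\ |z|\leq2R.\]
Moreover $\int_{B_T}|u-f|^2\leq CJ$, and $\min(1,|\omega|R)\leq C|e^{-i\omega t}-1|$ for some $|t|\leq R$. It follows that $J(R,B_{T/2})\leq CM$, which is \eqref{step}.
\end{proof}

\begin{prop}\label{prop_stream}
Let $\kappa>0$, and let $b$ be a Gaussian field with amplitude $\alpha\leq\frac12$ in $B_1$. Outside an event of probability at most $C_p\alpha^p$, the following holds. If $\frac12\leq|b|\leq2$ and $[b]_\gamma\leq1$ in $B_1$, then for every $\omega\in\R$ and $u\in H^2(B_1)$,
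\[\int_{B_{1/2}}|u-(u)_{B_{1/2}}|^2\leq\alpha^{-C}\cE(B_1).\]
\end{prop}

\begin{proof}
Let $r_0$ be the minimum of $\alpha^{4/\beta}$ and a small constant, and define $r_{k+1}$ by $r_{k+1}^{1-\beta}=r_k$. Let $n\geq0$ be the first integer with $\kappa>r_{n+1}^{1+2H+6\beta}$. If $n=0$, then $\kappa\geq\alpha^C$ and the ordinary Poincar\'e inequality suffices. So assume that $n\geq1$. Put
\[T_k=r_k^{1-2H-3\beta},\qquad\rho_k=\tfrac58+20\sqrt d\,(T_1+\dots+T_k)\leq\tfrac34,\qquad J_k=J(r_k,B_{\rho_k}).\]

For $k<n$, cover $B_{\rho_k}$ by balls of radius $T_{k+1}/2$ whose centers form a $T_{k+1}/4$-separated subset of it. Apply Proposition~\ref{prop_step}, with $r=r_{k+1}$, at each center and for each $v$ in an $r^{2\beta}$-net of $\{\frac12\leq|v|\leq2\}$. By \eqref{param}, the oscillation of $b$ on each of the enlarged balls is at most $Cr^{2\beta}$, so one of these vectors $v$ satisfies the hypothesis. The exceptional events have total probability at most
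\[\sum_{k\geq1}r_k^{-C}\exp(-r_k^{-\eta/4})\leq C_p\alpha^p.\]
Outside them, bounded overlap gives
\begin{equation}\label{recursion}
J_k\leq Cr_{k+1}^{-\eta}J_{k+1}+CT_{k+1}\cE(B_1)\quad\text{for }k<n.
\end{equation}

At the last scale we use the equation. The minimality of $n$ gives $\kappa\leq r_n$. Mollify the identity $i\omega u=\kappa\Delta u+b\cdot\nabla u-(Lu-i\omega u)$ at scale $r_n$. This bounds $|\omega|$ times the $L^2$ norm of the mollified function by $C\|\nabla u\|_{L^2}+\|Lu-i\omega u\|_{L^2}$. With the ordinary Poincar\'e inequality, we get
\[J_n\leq Cr_n^2\kappa^{-1}\cE(B_1)\leq Cr_{n+1}^{1-2H-8\beta}\cE(B_1)\leq r_n^{2s}\cE(B_1).\]
Now suppose that $J_{k+1}\leq r_{k+1}^{2s}\cE(B_1)$. Then \eqref{recursion} gives
\[J_k\leq Cr_{k+1}^{2s-\eta}\cE(B_1)\leq r_{k+1}^{2s-2\eta}\cE(B_1)=r_k^{2s}\cE(B_1).\]
By induction $J_0\leq\cE(B_1)$, and the second inequality in \eqref{chain} completes the proof.
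\end{proof}

\section{The stagnation set}\label{sec_stag}

In this section we remove the restriction on the speed. Proposition~\ref{prop_path} shows that two points at which $b$ is not small can be joined by a path on which it is not much smaller. Proposition~\ref{prop_away} deduces a Poincar\'e inequality on $\{|b|\geq\lambda\}$. In Theorem~\ref{thm_main} we apply that inequality at all scales. In both propositions we may assume that $\lambda$ is small, depending on $p$, since otherwise the bound on the probability is trivial. The exponents do not depend on $p$.

\begin{prop}\label{prop_path}
Assume \eqref{local} and let $\lambda\in(0,1)$. Outside an event of probability at most $C_p\lambda^p$, any two points of $Q\cap\{|b|\geq\lambda\}$ are joined by a path in $2Q$ on which $|b|\geq\lambda^C$.
\end{prop}

\begin{proof}
Define
\[w=\lambda^{3/\gamma},\quad\tau=w^{\sigma+1},\quad k=\lceil2/\gamma\rceil+2,\quad M=\lceil(\lambda\tau)^{-1}\rceil,\quad\nu=\tfrac18\tau M^{-k}.\]
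If $[b]_\gamma\leq\lambda^{-1}$, then $|b|\geq\lambda/2$ within distance $10dw$ of every point at which $|b|\geq\lambda$. By \eqref{holder} and a union bound, it suffices to consider two distinct points $x,x'\in w\Z^d\cap Q$, and to join $B_{2w}(x)$ to $B_{2w}(x')$ by a path on which $|b|>\nu$.

Choose coordinates in which $x=0$ and $x'=le_2$. Let $p$ be an integer, and consider the planar rectangles
\[\mathcal R_q=[0,w]\times[0,l]\times\{qw/p\}\times\{0\}^{d-3},\qquad q=1,\dots,p.\]
Suppose that the required path does not exist. By planar duality, each $\mathcal R_q$ then contains a simple path from $\{x_1=0\}$ to $\{x_1=w\}$ on which $|b|<2\nu$. Call a field \emph{blocking} on $\mathcal R_q$ if it has such a path and its $\gamma$-H\"older seminorm on $\mathcal R_q$ is at most $\lambda^{-1}$. Let $\mathcal S$ be the set of fields that are blocking on every $\mathcal R_q$. We will show that $\P[b\in\mathcal S]\leq2\lambda^{p/2}$. Since $p$ is arbitrary, this is enough.

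Fix smooth functions $\varphi_1,\dots,\varphi_k$ with $\varphi_i(i'/(k+1))=\delta_{ii'}$. Let $j\mapsto n(j)$ be a bijection from $\mathcal I=\{0,\dots,M-1\}^k$ to $\{0,\dots,M^k-1\}$. For $j\in\mathcal I$ put
\[h_j(x)=\frac{\tau n(j)}{M^k}\,e_3+\frac\tau M\sum_{i=1}^kj_i\,\varphi_i(x_1/w)\,e_2.\]

We claim that, for any field $b$ and any $q$, the field $b+h_j$ is blocking on $\mathcal R_q$ for at most $M^{k-1}$ indices $j$. For $j\neq j'$ we have $|h_j-h_{j'}|\geq8\nu$ everywhere, so the corresponding paths are disjoint. The paths are therefore linearly ordered from bottom to top. Let $z_{j,i}$ be the height of the highest point of the $j$th path on the line $\{x_1=iw/(k+1)\}$. For each $i$, these heights respect the order of the paths.

The fields $h_j$ and $h_{j'}$ are constant on each such line, and on one of the lines they differ by at least $\tau/M$. On that line the H\"older bound gives
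\[\tau/M\leq4\nu+\lambda^{-1}|z_{j,i}-z_{j',i}|^\gamma.\]
Hence $|z_{j,i}-z_{j',i}|\geq(2M^2)^{-1/\gamma}$. The sums $\sum_iz_{j,i}\in[0,kl]$ are thus separated by at least this amount. There are at most $CM^{2/\gamma}\leq M^{k-1}$ of them, which proves the claim.

The field $h_j$ has a stream matrix whose nonzero entries are, up to sign, primitives in $x_1$ of its components. Multiply this matrix by a cutoff that equals one near $\mathcal R_q$ and is supported within distance $w/(3p)$ of it. The product has $H^\sigma$ norm at most $C_pw$. For $\mathbf j=(j^1,\dots,j^p)\in\mathcal I^p$, adding these localized fields gives a field $h_{\mathbf j}$ with $\|h_{\mathbf j}\|_{\mathcal H}\leq1$ that equals $h_{j^q}$ on $\mathcal R_q$.

By the claim, $b+h_{\mathbf j}\in\mathcal S$ for at most a fraction $M^{-p}$ of the indices $\mathbf j$. Averaging \eqref{cm} over $\mathbf j$ gives $\P[b\in\mathcal S]^2\leq eM^{-p}\leq4\lambda^p$.
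\end{proof}

\begin{prop}\label{prop_away}
Assume \eqref{local}, and let $\kappa>0$ and $\lambda\in(0,1)$. There is an exponent $C_1$ such that, outside an event of probability at most $C_p\lambda^p$, the following holds. If $\inf_Q|b|\leq\lambda^{-1}$, then $|Q\cap\{|b|\geq4\lambda\}|\geq\lambda^{C_1}$, and for every $\omega\in\R$ and $u\in H^2(3Q)$ there is $c\in\mathbb C$ with
\[\int_{Q\cap\{|b|\geq\lambda\}}|u-c|^2\leq\lambda^{-C_1}\cE(3Q).\]
\end{prop}

\begin{proof}
By \eqref{holder} we may assume that $[b]_\gamma\leq\lambda^{-1}$, and so that $|b|\leq C\lambda^{-1}$ in $3Q$.

Fix $p$ distinct points of $Q$. By the amplitude condition, any vector of values at these points is attained by a shift whose Cameron--Martin norm is at most $C_p$ times the length of that vector. The values of $b$ at these points therefore have a joint density bounded by $C_p$. Outside an event of probability $C_p\lambda^p$, one of them has modulus at least $8\lambda$. The H\"older bound then gives the first assertion.

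Let $\nu=\lambda^C\leq\lambda$ be the level in Proposition~\ref{prop_path}, and let $\delta=\nu^{3/\gamma}$. The oscillation of $b$ on a ball of radius $\delta$ is at most $C\nu^2$. Consider the points $x\in\frac\delta{10d}\Z^d$ within distance $\delta$ of $2Q$, and the dyadic numbers $\mu\in[\nu/4,C/\lambda]$. By \eqref{rescale}, each field $\mu^{-1}b(x+\delta\,\cdot)$ has amplitude $\lambda^C$ in $B_1$. We apply Proposition~\ref{prop_stream} to all of these fields, of which there are at most $\lambda^{-C}$.

If $|b(x)|\geq\nu/2$, choose $\mu$ within a factor $\sqrt2$ of $|b(x)|$. The hypotheses of Proposition~\ref{prop_stream} are then satisfied, so
\[\fint_{B_{\delta/2}(x)}|u-(u)_{B_{\delta/2}(x)}|^2\leq\lambda^{-C}\cE(3Q).\]
Such balls cover $Q\cap\{|b|\geq\lambda\}$ and the paths of Proposition~\ref{prop_path}. Any two balls of the first cover are therefore joined by a chain of at most $\lambda^{-C}$ such balls, in which consecutive balls overlap in a fixed fraction of their volume. Their averages differ by at most $\lambda^{-C}\cE(3Q)^{1/2}$, and the second assertion follows.
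\end{proof}

\begin{thm}\label{thm_main}
Let $d\geq3$ and $H\in(0,\frac12)$. Let $b$ be a Gaussian field that satisfies \eqref{local} and $\E|b(0)|^2\leq K^2$. For every $\kappa>0$ there is a random variable $\Lambda_\kappa$, with $\E[\Lambda_\kappa^p]\leq C_p$ for every $p<\infty$, such that for every $\omega\in\R$ and $u\in H^2(3Q)$,
\[\int_Q|u-(u)_Q|^2\leq\Lambda_\kappa\,\cE(3Q).\]
\end{thm}

\begin{proof}
Put
\[\ve=\min\Big(\frac H2,\frac{1-H}{4C_1}\Big),\qquad R_k=2^{-k},\qquad\ell_k=R_k^{H+\ve}.\]
For each dyadic cube $P\subseteq Q$ with side $R_k$ and center $x_P$, apply Proposition~\ref{prop_away} to $R_k^{-H}b(x_P+R_k\,\cdot)$ with $\lambda=R_k^\ve$. Call $P$ \emph{slow} if $\inf_P|b|\leq R_k^{H-\ve}$. The parent $\widehat P$ of a slow cube is slow.

Choose $k_*\geq1$ so that $\ell_{k-1}\leq R_k^{H-\ve}$ for $k>k_*$. Let $k_0\geq k_*$ be the least integer with the following three properties. First, $|b(0)|\leq\ell_{k_0}^{-1}$. Second, the exceptional event for $Q$ with $\lambda=\ell_{k_0}$ does not occur. Third, no exceptional event occurs for a cube of generation $k>k_0$. A union bound gives $\P[k_0>k]\leq C_p2^{-pk}$.

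There is now a constant $c_Q$ with
\[\int_{Q\cap\{|b|\geq\ell_{k_0}\}}|u-c_Q|^2\leq2^{Ck_0}\cE(3Q).\]
Let $P$ be a slow cube of generation $k>k_0$. By the scaling that follows \eqref{rescale}, and since $\ell_{k-1}\leq4\ell_k$, there is a constant $c_P$ with
\[\int_{P\cap\{|b|\geq\ell_k\}}|u-c_P|^2\leq R_k^{1-H-C_1\ve}\cE(3P),\qquad|P\cap\{|b|\geq\ell_{k-1}\}|\geq R_k^{C_1\ve}|P|.\]
Comparing $c_P$ and $c_{\widehat P}$ on the last set gives
\[|P|\,|c_P-c_{\widehat P}|^2\leq CR_k^{(1-H)/2}\cE(3\widehat P)\quad\text{for }k>k_0+1.\]
For $k=k_0+1$ we set $c_{\widehat P}=c_Q$. The same comparison then bounds the sum of $|P|\,|c_P-c_Q|^2$ over the slow cubes of this generation by $2^{Ck_0}\cE(3Q)$.

Each $b(x)$ has a density, so almost surely $b\neq0$ almost everywhere. For a point $x$ with $b(x)\neq0$, let $k\geq k_0$ be least such that $|b(x)|\geq\ell_k$. If $k>k_0$, then $|b(x)|<\ell_{k-1}$, so the cube of generation $k$ that contains $x$ is slow, as are its ancestors. Telescoping gives, almost everywhere in $Q$,
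\[|u-c_Q|\leq\mathbf 1_{\{|b|\geq\ell_{k_0}\}}|u-c_Q|+\sum_{k>k_0}\ \sum_{P\text{ slow, of side }R_k}\mathbf 1_P\left(\mathbf 1_{\{|b|\geq\ell_k\}}|u-c_P|+|c_P-c_{\widehat P}|\right).\]
In each generation the enlarged cubes have bounded overlap, and $\sum_kR_k^{(1-H)/4}<\infty$. Taking $L^2$ norms proves the theorem with $\Lambda_\kappa=2^{Ck_0}$.
\end{proof}

\section{Eddy diffusivity and anomalous dissipation}\label{sec_app}

In this section we deduce the first two theorems of the introduction from Theorem~\ref{thm_main}. The constants may now depend on the bounds in \eqref{standing}.

The field $S$ is ergodic, and its $C^1(Q)$ norm has moments of all orders. By \cite[Proposition~2.3]{Feh}, for each $\kappa>0$ and $e\in\R^d$ there is a unique stationary, square-integrable, mean zero gradient $\nabla\phi_e$ that satisfies the equation in \eqref{abar}. The same proposition gives the energy identity $\kappa\E|\nabla\phi_e|^2=-\E[Se\cdot\nabla\phi_e]$. Equivalently,
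\begin{equation}\label{energy}
\overline a_\kappa e\cdot e=\kappa\,\E|e+\nabla\phi_e|^2.
\end{equation}

\begin{thm}\label{thm_eddy}
Assume \eqref{standing}. There exists $C<\infty$ such that $\overline a_\kappa e\cdot e\geq C^{-1}|e|^2$ and $|\overline a_\kappa e|\leq C|e|$ for every $\kappa\in(0,1]$ and $e\in\R^d$.
\end{thm}

\begin{proof}
Let $|e|=1$ and $u=e\cdot x+\phi_e$. Then $Lu=0$, and $u\in H^2_{\mathrm{loc}}$ because $b$ is locally bounded. Let $G\geq0$ be any random variable with $\E[G^4]\leq C$. Theorem~\ref{thm_main} with $\omega=0$, the Cauchy--Schwarz inequality, stationarity and \eqref{energy} give
\begin{equation}\label{dual}
\E\left[G\,\|u-(u)_Q\|_{L^2(Q)}\right]\leq\E[G^2\Lambda_\kappa]^{1/2}\,\E\Big[\kappa\int_{3Q}|\nabla u|^2\Big]^{1/2}\leq C(\overline a_\kappa e\cdot e)^{1/2}.
\end{equation}
Fix $\chi\in C_c^\infty(Q)$ with integral one. By stationarity and integration by parts,
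\[1=\E\int\chi\,e\cdot\nabla u=-\E\int(u-(u)_Q)\,e\cdot\nabla\chi.\]
The lower bound follows from \eqref{dual} with $G=1$. In the same way,
\[|\overline a_\kappa e-\kappa e|=\Big|\E\int\chi S\nabla u\Big|\leq C\,\E\left[\|S\|_{C^1(Q)}\|u-(u)_Q\|_{L^2(Q)}\right]\leq C|\overline a_\kappa e|^{1/2},\]
which gives the upper bound.
\end{proof}

For the second application we use a theorem of Wei \cite[Theorem~1.3]{Wei}. If $A$ is an m-accretive operator on a Hilbert space, then for $t\geq0$
\begin{equation}\label{wei}
\|e^{-tA}\|\leq e^{\pi/2-t\Psi},\qquad\Psi=\inf\left\{\|(A-i\omega)u\|:\omega\in\R,\ u\in D(A),\ \|u\|=1\right\}.
\end{equation}

\begin{thm}\label{thm_diss}
Assume \eqref{standing} on $\T^d$. There are random variables $\Lambda_\kappa\geq1$, with $\sup_{\kappa>0}\E[\Lambda_\kappa^p]<\infty$ for every $p<\infty$, such that for every mean zero $\theta_0\in L^2(\T^d)$ and $t\geq0$,
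\[\|e^{tL}\theta_0\|_{L^2}\leq e^{\pi/2-t/\Lambda_\kappa}\|\theta_0\|_{L^2}.\]
Along any sequence $\kappa_n\to0$ we have $\liminf_n\Lambda_{\kappa_n}<\infty$ almost surely.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm_main} to the finitely many unit cubes of $\T^d$ that are centered at points of $\frac12\Z^d$. Neighboring cubes overlap, so $\|u\|_{L^2}^2\leq\Lambda\,\cE(\T^d)$ for every $\omega$ and every mean zero $u\in H^2(\T^d)$. Here $\Lambda\geq1$ has all moments bounded uniformly in $\kappa$.

Let $\|u\|_{L^2}=1$ and $F=Lu-i\omega u$. Since $b$ is divergence-free,
\[\kappa\|\nabla u\|_{L^2}^2=-\operatorname{Re}\int F\overline u\leq\|F\|_{L^2}.\]
Therefore $1\leq\Lambda(\|F\|_{L^2}+\|F\|_{L^2}^2)$, and so $\|F\|_{L^2}\geq(2\Lambda)^{-1}$. The operator $-L$, with domain $H^2$, is m-accretive on mean zero functions. Thus \eqref{wei} proves the estimate with $\Lambda_\kappa=2\Lambda$. The last assertion follows from Fatou's lemma.
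\end{proof}

\end{document}
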